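\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Tunneling between winding sectors of the XY model\\ in the ordered phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

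\begin{abstract}
We study the classical XY model on the discrete torus of side $L$ in dimension $d\ge3$, evolving by single-spin Metropolis updates at a fixed inverse temperature $\beta$. In the ordered phase the local magnetization has a winding vector, and the configurations with a given winding vector model a persistent current in a superfluid. We prove that, with high probability, the tunneling time between two such sectors is $\exp(\Theta(L^{d-2}\log L))$. This holds for all large $\beta$, and for all but countably many $\beta$ above the critical point. The constant in the exponent lies between $2\pi\beta m^2$ and $2\pi\beta\kappa$, where $m$ is the magnetization and $\kappa$ the nearest-neighbor correlation, so it equals $2\pi\beta+O(1)$ at low temperature. The lower bound carries over to the mixing time and to the inverse spectral gap.
\end{abstract}

\section{Introduction and main results}

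\subsection{Model description}
The XY model is the simplest lattice spin system with a continuous symmetry, and it is the standard classical model of a superfluid.

Let $d\ge3$, let $L$ be even, and let $\Lambda=(\Z/L\Z)^d$. The edges of $\Lambda$ are the pairs $e=(x,x+e_i)$, and we write $\nabla_ef=f(x+e_i)-f(x)$. A configuration is a family of angles $\theta\in\cX=(\R/2\pi\Z)^\Lambda$, and its spins are the unit vectors $S_x=e^{i\theta_x}\in\CC\simeq\R^2$. The \emph{energy} and the \emph{Gibbs measure} at inverse temperature $\beta>0$ are
\[
H(\theta):=\sum_e(1-\cos\nabla_e\theta)=\frac12\sum_e|\nabla_eS|^2,
\qquad
\mu(d\theta)\propto e^{-\beta H(\theta)}\,d\theta .
\]

The system evolves by the \emph{Metropolis chain} $(X_t)_{t\ge0}$. In one step it picks a vertex $x$ and an angle $\alpha$ uniformly at random, and proposes the configuration $\theta^{x,\alpha}$ in which $\theta_x$ is replaced by $\alpha$. The proposal is accepted with probability $e^{-\beta[H(\theta^{x,\alpha})-H(\theta)]^+}$. The transition kernel $P$ is reversible with respect to $\mu$.

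Two quantities of the model on $\Z^d$ enter our results. Let
\[
p(\beta):=\lim_{L\to\infty}L^{-d}\log\int e^{\beta\sum_e\cos\nabla_e\theta}\,d\theta
\]
be the pressure, which is convex in $\beta$, and set
\[
\kappa(\beta):=\frac{p'(\beta+)}{d}\le1,
\qquad
m(\beta):=\inf\big\{|\nu(S_0)|:\ \nu\text{ is a translation-ergodic Gibbs measure}\big\}.
\]
Thus $\kappa$ is the nearest-neighbor correlation, and $m>0$ means that every pure phase is magnetized.

\subsection{Main results}
We keep $\beta$ fixed and let $L\to\infty$ along even integers. At any positive temperature the spins form small vortex loops with positive density, so winding numbers have to be read off a local average. Put
\[
R:=\lceil(\log L)^2\rceil,\qquad B_x:=x+\{0,\dots,R-1\}^d,\qquad u(x):=R^{-d}\sum_{y\in B_x}S_y .
\]
A \emph{row} in direction $i$ is one of the $L^{d-1}$ cycles of $\Lambda$ parallel to $e_i$. The \emph{winding number} of such a row $r$ is the integer
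\[
W(r):=\frac1{2\pi}\sum_{x\in r}\Arg\frac{u(x+e_i)}{u(x)},\qquad \Arg\in(-\pi,\pi],
\]
with $W(r):=0$ if $u$ vanishes somewhere on $r$. Let $F_{i,a}(\theta)$ be the fraction of the rows in direction $i$ that have winding number $a$. For $w\in\Z^d$, the \emph{winding sector} $\Omega_w$ is defined by majority:
\[
\Omega_w:=\{\theta\in\cX:\ F_{i,w_i}(\theta)>1/2\ \text{ for }i=1,\dots,d\}.
\]
The sectors are pairwise disjoint. For large $L$ the sector $\Omega_w$ contains the \emph{twisted configuration} $t_w(x):=2\pi\,w\cdot x/L$.

For $A\subset\cX$, let $\tau^w_A$ be the first time at which the chain is in $A$ when $X_0$ has law $\mu(\,\cdot\mid\Omega_w)$. We call $\tau^w_{\Omega_{w'}}$ the \emph{tunneling time} from $w$ to $w'$. The \emph{mixing time} and the \emph{spectral gap} are
\[
t^{\rm mix}_L(\eps):=\min\Big\{t:\ \sup_\theta\|P^t(\theta,\cdot)-\mu\|_{\rm TV}\le\eps\Big\},
\qquad
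\rho_L:=\inf_g\frac{\cE(g)}{\operatorname{Var}_\mu(g)},
\]
where $\cE(g):=\int g\,(g-Pg)\,d\mu$ is the Dirichlet form.

\begin{thm}[Tunneling of the XY model in the ordered phase]\label{thm:main}
Let $d\ge3$, and let $\beta$ be such that $m=m(\beta)>0$. Write $\kappa=\kappa(\beta)$ and
\[
\Gamma_L:=2\pi L^{d-2}\log L .
\]
Fix distinct $w,w'\in\Z^d$.
\begin{itemize}
\item[\textup{(i)}] For every $\eps>0$,
\[
\lim_{L\to\infty}\PP\Big(e^{(\beta m^2-\eps)\Gamma_L}<\tau^w_{\cX\setminus\Omega_w}\le\tau^w_{\Omega_{w'}}<e^{(\beta\kappa+\eps)\Gamma_L}\Big)=1 .
\]
\item[\textup{(ii)}] For every $\eps\in(0,1)$,
\[
\liminf_{L\to\infty}\frac{\log t^{\rm mix}_L(\eps)}{\Gamma_L}\ge\beta m^2
\qquad\text{and}\qquad
\liminf_{L\to\infty}\frac{\log(1/\rho_L)}{\Gamma_L}\ge\beta m^2 .
\]
\item[\textup{(iii)}] The lower bounds on $\tau^w_{\cX\setminus\Omega_w}$ and on the mixing time hold also for the Langevin dynamics $d\theta_x=-\beta\,\partial_{\theta_x}H\,dt+\sqrt2\,db_x$, where the $b_x$ are independent Brownian motions.
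\end{itemize}
\end{thm}

The theorem is not perturbative. Let $m^*(\beta)$ be the spontaneous magnetization, that is, the magnetization of the Gibbs measure obtained from the boundary condition $\theta\equiv0$. The critical point $\beta_c:=\inf\{\beta:m^*(\beta)>0\}$ is finite for $d\ge3$ \cite{FSS}.

\begin{cor}[Range of temperatures]\label{cor:main}
Let $d\ge3$.
\begin{itemize}
\item[\textup{(i)}] Theorem~\ref{thm:main} holds with $m=m^*(\beta)>0$ at every $\beta>\beta_c$ where $p$ is differentiable, hence at all but countably many $\beta>\beta_c$.
\item[\textup{(ii)}] There is a constant $C_d$ such that Theorem~\ref{thm:main} holds at every $\beta>C_d$. For these $\beta$ and every $\eps>0$,
\[
\lim_{L\to\infty}\PP\Big(\beta-C_d-\eps<\frac{\log\tau^w_{\Omega_{w'}}}{2\pi L^{d-2}\log L}<\beta+\eps\Big)=1 .
\]
\end{itemize}
\end{cor}

These statements settle the order of the logarithm of the tunneling time, and its constant to leading order in $\beta$. Two things are not proved here. We do not identify the constant at fixed $\beta$, where we expect both $m^2$ and $\kappa$ to be replaced by the helicity modulus of \cite{FBJ}. We also give no upper bound from the worst starting configuration, and hence none on the mixing time.

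\subsection{Related results and discussion}
The flow of a superfluid around a ring is not an equilibrium state, yet it hardly decays. Iordanskii \cite{Io} and Langer and Fisher \cite{LF} explained this by arguing that the decay requires the thermal nucleation of a vortex ring, and that a ring of radius $r$ has energy of order $r\log r$. For a bounded winding vector the ring must reach the size of the system. This suggests a lifetime $\exp(\Theta(L\log L))$ in three dimensions, which Theorem~\ref{thm:main} confirms for the XY model.

The closest rigorous results that we know concern one dimension. Cosco and Shapira \cite{CS} proved metastability of the winding number in a periodic XY chain. Caputo, Ott and Shapira \cite{COS} showed how topology governs the relaxation time of one-dimensional $O(N)$ models. In one dimension the barrier stays bounded as the system grows, so the effect needs $\beta\to\infty$. We know of no earlier superpolynomial lower bound on the mixing time of the XY model on the torus at a fixed temperature.

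For the Ginzburg--Landau functional, which has no thermal noise, local minimizers in each homotopy class were constructed by Rubinstein and Sternberg \cite{RS}. Barriers between homotopy classes were studied by Almeida \cite{Al} and, for related functionals, by Stern \cite{St}. From this field we use a theorem of Jerrard and Soner \cite{JS}.

For discrete spins, tunneling is driven by interfaces and takes a time $\exp(\Theta(L^{d-1}))$; see \cite{Th,CGMS,GL}. Slow mixing of $\Z_2$ gauge theories on the torus is proved in \cite{Ma}. Our starting point is the work of Nardi and Zocca \cite{NZ}, refined and extended in \cite{BGN,KS3,KSL}. They showed that the energy barrier between the ground states of the Potts model on the $L\times L$ torus is $2L+2$. Their lower bound rests on the fact that a row or column that is not monochromatic (not a \emph{bridge}) carries at least two disagreements. Their upper bound is a path that builds one bridge of the new color and then expands it.

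We apply this idea to the winding numbers. The rows in a given direction are indexed by a torus of dimension $d-1$, and $W$ is a Potts configuration on that torus with colors in $\Z$. A disagreement between neighboring rows signals a vortex between them, and a long vortex costs about $\pi\log L$ per disagreement. The barrier $\Gamma_L=\pi\log L\cdot2L^{d-2}$ is therefore a Potts barrier, and the factor $\log L$ takes over the role that $\beta\to\infty$ plays in \cite{NZ}.

The difficulty is that $\Gamma_L$ is far smaller than the thermal energy, which is of order $L^d$. We separate the two by a smoothing algorithm, modeled on $\ell^1$-penalized least squares \cite{Ti}. It replaces $u$ by a uniformly close field whose energy has exponential tails, with no term proportional to the volume.

\section{Geometry of XY configurations and free energy landscape analysis}\label{sec2}

In this section we establish the equilibrium estimates from which Theorem~\ref{thm:main} is deduced in Section~\ref{sec3}. A \emph{path} is a finite sequence of configurations in which consecutive terms differ in at most one vertex. The \emph{critical set}
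\[
\cC:=\big\{\theta\in\cX:\ |F_{i,a}(\theta)-1/2|\le L^{-1/2}\ \text{ for some }i\text{ and some }a\in\Z\big\}
\]
consists of the configurations in which a majority is about to be won or lost.

\begin{thm}[Structure of the free energy landscape]\label{thm:struct}
Assume $d\ge3$ and $m>0$, and fix distinct $w,w'\in\Z^d$.
\begin{itemize}
\item[\textup{(i)}] $\mu(\cC)\le\exp\big(-(\beta m^2-o(1))\Gamma_L\big)$.
\item[\textup{(ii)}] $\mu(\Omega_0)\to1$ and $\mu(\Omega_w)\ge e^{-o(\Gamma_L)}$.
\item[\textup{(iii)}] There is a path $0=\phi_0,\dots,\phi_M$ with $M\le L^{O(1)}$ such that, for every $\eps>0$, the set
\[
\cG_\eps:=\Big\{\theta:\ \theta+\phi_M\in\Omega_{w'},\ \ \max_jH(\theta+\phi_j)-H(\theta)\le(\kappa+\eps)\Gamma_L\Big\}
\]
satisfies $\mu(\cG_\eps\mid\Omega_w)\to1$.
\end{itemize}
\end{thm}

Subsection~\ref{s21} collects notation and standard tools. In Subsection~\ref{s22} we show that most rows have a robust winding number, and we prove the perimeter bound based on bridges. The smoothing algorithm is the subject of Subsection~\ref{s23}. Subsection~\ref{s24} constructs the reference path, and Subsection~\ref{s25} gives the matching lower bound on the energy. Subsection~\ref{s26} assembles the proof of Theorem~\ref{thm:struct}.

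\subsection{Definitions and notation}\label{s21}
Throughout the section $\delta\in(0,m/4)$ is a fixed parameter. Unless stated otherwise, constants $c,C>0$ may depend on all fixed parameters, but not on $L$. For a function $f$ on $\Lambda$ we write
\[
D(f):=\frac12\sum_e|\nabla_ef|^2 .
\]
We denote by $G$ the inverse of the Laplacian $\nabla^*\nabla$ on functions of mean zero, extended by $0$ on constants. Inner products are real and unnormalized. Note that $|\nabla_eu|\le2/R$ for every edge $e$. We use three standard facts.

\smallskip
\emph{Gaussian domination} \cite{FSS}. For even $L$ and every $\R^2$-valued function $h$ on the edges,
\begin{equation}\label{eq:GD}
\E_\mu\exp\big(\beta\langle h,\nabla S\rangle\big)\le\exp\big(\tfrac\beta2\|h\|_2^2\big).
\end{equation}
This is often stated for gradients $h$. The general case follows by projecting $h$ orthogonally onto the gradients.

\smallskip
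\emph{Volume-order large deviations} \cite[Chapters 15 and 16]{Ge}. Let $f$ be a continuous local function with $\nu(f)\ge a$ for every translation-invariant Gibbs measure $\nu$, and let $a'<a$. Let $f_B$ be the average of those translates of $f$ that are supported in a cube $B$. There is $c>0$ such that, for all large cubes $B$ and all boundary conditions $\zeta$, the Gibbs measure on $B$ satisfies
\begin{equation}\label{eq:LD}
\mu_B^\zeta(f_B\le a')\le e^{-c|B|}.
\end{equation}
Indeed, $|B|^{-1}\log\mu^\zeta_B(e^{-t|B|f_B})$ converges uniformly in $\zeta$ to a difference of pressures. By the variational principle, the right derivative of the limit at $t=0$ is $-\inf_\nu\nu(f)\le-a$. Markov's inequality with a small $t>0$ gives \eqref{eq:LD}.

\smallskip
\emph{A trace bound.} Consider a torus or a cube of side $n$, with its own graph Laplacian and the corresponding operator $G$. Let $T$ map a function to its averages over all subcubes of side $\ell$. Then, with $C=C(d)$,
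\begin{equation}\label{eq:trace}
\|G\|\le Cn^2,\qquad \Tr(TGT^*)\le Cn^d\ell^{2-d}.
\end{equation}
To see this, recall that the eigenvalues $\lambda$ of the Laplacian are indexed by integer vectors $j$ and are comparable to $|j|^2/n^2$. This gives the first bound. Since $d\ge3$, it also gives $\sum_{0<\lambda\le\ell^{-2}}\lambda^{-1}\le Cn^d\ell^{2-d}$, which controls the contribution of these eigenvalues to the trace because $\|T\|\le1$. The other eigenvalues contribute at most $\ell^2\Tr(TT^*)\le\ell^2n^d\ell^{-d}$.

\subsection{Local geometric properties: Defects, bridges and crosses}\label{s22}
Let $B\subset\Lambda$ be a cube of side $r$, where $2\ell\le r<L$, and let $u_B$ be the average of $S$ over $B$. Let $Q_\ell(B)$ be the mean of $|u_{B'}-u_B|^2$ over all subcubes $B'\subset B$ of side $\ell$.

\begin{lem}[Fluctuations inside cubes]\label{lem:fluct}
There is $C_0=C_0(d)$ such that, for every $\beta>0$ and any disjoint cubes $B^1,\dots,B^n$ of side $r$,
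\[
\mu\big(Q_\ell(B^j)\ge4C_0\beta^{-1}\ell^{2-d}\ \text{ for all }j\big)\le\exp\big(-\tfrac n2(r/\ell)^{d-2}\big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:GD}, the vector $Y=\sqrt\beta\,\nabla S$ satisfies $\E e^{\langle h,Y\rangle}\le e^{\|h\|_2^2/2}$ for all $h$. Let $N$ be a symmetric matrix with $0\le N\le1/2$, and let $Z$ be an independent standard Gaussian vector. Then
\begin{equation}\label{eq:quad}
\E e^{\frac12\langle Y,NY\rangle}=\E e^{\langle N^{1/2}Z,Y\rangle}\le\E e^{\frac12\langle Z,NZ\rangle}=\det(1-N)^{-1/2}\le e^{\Tr N}.
\end{equation}
On a cube $B$ we have $S-u_B=G\nabla^*\nabla S$, where the operators are those of $B$. Hence
\[
Q_\ell(B)=\frac{\|TG\nabla^*Y\|_2^2}{\beta(r-\ell+1)^d}=:\langle Y,N_BY\rangle ,
\]
and $N_B$ involves only the edges inside $B$. By \eqref{eq:trace}, there is $C_0(d)$ with $\|N_B\|\le C_0\beta^{-1}r^{2-d}$ and $\Tr N_B\le C_0\beta^{-1}\ell^{2-d}$. Apply \eqref{eq:quad} to the block-diagonal matrix $N=\frac{\beta r^{d-2}}{2C_0}\sum_jN_{B^j}$. Its trace is at most $\frac n2(r/\ell)^{d-2}$. On the event in the statement, $\frac12\langle Y,NY\rangle\ge n(r/\ell)^{d-2}$. Markov's inequality concludes the proof.
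\end{proof}

A vertex $x$ is a \emph{defect} if $|u(x)|<m-\delta$, and a row is \emph{regular} if it contains no defect. Let $\cD$ be the set of configurations with at least $2(2R+1)^dL^{d-2}$ defects. Outside $\cD$, the fraction of rows that are not regular is $O(R^d/L)=o(L^{-1/2})$.

\begin{lem}[Defects are rare]\label{lem:defects}
For large $L$ we have $\mu(\cD)\le\exp(-c\,\Gamma_L\log L)$.
\end{lem}

\begin{proof}
Fix $\ell$ with $4C_0\beta^{-1}\ell^{2-d}\le\delta^2/4$, and let $f=|u_{B'}|^2$ for a cube $B'$ of side $\ell$. By Jensen's inequality, $\nu(f)\ge m^2$ for every ergodic Gibbs measure $\nu$. By ergodic decomposition, the same holds for every translation-invariant one. The triangle inequality gives $|u(x)|\ge f_{B_x}^{1/2}-Q_\ell(B_x)^{1/2}$. So every defect $x$ is of one of two types:
\[
f_{B_x}\le(m-\delta/2)^2\qquad\text{or}\qquad Q_\ell(B_x)\ge\delta^2/4 .
\]
Put $n=L^{d-2}$. On $\cD$ we can greedily select $2n$ defects at mutual sup-distances larger than $R$, and $n$ of them have the same type. Their cubes are disjoint and not adjacent. For $n$ prescribed vertices with this property, the first type has probability at most $e^{-cnR^d}$, by \eqref{eq:LD} and the Markov property. The second has probability at most $e^{-cnR^{d-2}}$, by Lemma~\ref{lem:fluct}. Hence $\mu(\cD)\le2L^{dn}e^{-cnR^{d-2}}$, and $R^{d-2}\ge(\log L)^2$.
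\end{proof}

\begin{lem}[Stability of the sectors]\label{lem:stable}
Fix $z\in\Z^d$. For large $L$ and every $w\in\Z^d$ the following hold.
\begin{itemize}
\item[\textup{(a)}] If $\theta\in\Omega_w\setminus\cC$ and $\theta'$ differs from $\theta$ in one vertex, then $\theta'\in\Omega_w$.
\item[\textup{(b)}] Let $\theta\in\Omega_w\setminus(\cC\cup\cD)$ and $\alpha\in\R$. If every angle of $\theta'$ is within $m/4$ of the corresponding angle of $\theta+t_z+\alpha$, then $\theta'\in\Omega_{w+z}$.
\end{itemize}
\end{lem}

\begin{proof}
In both cases $F_{i,w_i}(\theta)>1/2+L^{-1/2}$ for every $i$. A single update changes $u$ on at most $R^{d-1}$ rows in each direction, which gives (a).

In (b), the local magnetization $u'$ of $\theta'$ satisfies $|u'-e^{i(t_z+\alpha)}u|\le m/4+O(R/L)$. Both fields vary by $O(1/R)$ along an edge, and $|u|\ge3m/4$ on a regular row. On such a row the linear homotopy between the two closed polygons avoids the origin. So every regular row in direction $i$ has its winding number shifted by $z_i$. The other rows form a fraction $o(L^{-1/2})$.
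\end{proof}

After rescaling, the rows of one color become a subset of $\T^k=(\R/\Z)^k$ with $k=d-1$. The next lemma is the continuum form of the lower bound in \cite{NZ}. Here $\Per$ denotes the Euclidean perimeter.

\begin{lem}[Bridges and crosses]\label{lem:bridge}
If $k\ge2$ and $A\subset\T^k$ has measure $1/2$, then $\Per(A)\ge2$.
\end{lem}

\begin{proof}
We may assume that the perimeter is finite. Let first $k=2$. Call a horizontal or vertical circle a \emph{bridge} if $\one_A$ is almost everywhere constant on it. On any other such circle $\one_A$ has variation at least $2$. So if almost no horizontal circle is a bridge, slicing gives $\Per(A)\ge2$, and the same goes for vertical circles.

Otherwise there are bridges of positive measure in both directions. By Fubini's theorem almost all of them have the same color, and after passing to the complement we may assume that they avoid $A$. Cut the torus along a \emph{cross} made of two generic bridges. Then $A$ becomes a planar set with the same perimeter, and the isoperimetric inequality gives $\Per(A)\ge\sqrt{2\pi}>2$.

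For general $k$ we use Hadwiger's theorem \cite{Ha,BM}: a subset of the open unit cube with measure $1/2$ has relative perimeter at least $1$. By continuity, the torus can be split in the first direction into two slabs of width $1/2$, in each of which $A$ has density $1/2$. Keep the slab in which the relative perimeter is smaller, and repeat in the other directions. We end with a cube of side $1/2$ in which $A$ has density $1/2$ and relative perimeter at most $2^{-k}\Per(A)$. By Hadwiger's theorem this relative perimeter is at least $2^{1-k}$.
\end{proof}

\subsection{Smoothing algorithm}\label{s23}
The energy $D(u)$ is still dominated by thermal noise. The next proposition removes the noise at the price of a small uniform error.

\begin{prop}[Smoothing algorithm]\label{prop:smooth}
For large $L$ there is a measurable map assigning to each $\theta\in\cX$ a field $V:\Lambda\to\CC$ such that
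\[
\max_x|V(x)-u(x)|\le\delta\qquad\text{and}\qquad\E_\mu\,e^{\beta D(V)}\le2 .
\]
\end{prop}

\begin{proof}
Let $K$ be the averaging operator with $u=KS$, and let $\bar S$ be the mean of $S$ over $\Lambda$. All diagonal entries of $KGK^*$ have the same value $\gamma>0$, and $\gamma\le CR^{2-d}$ by \eqref{eq:trace}. Put $a:=\delta/(4\gamma)$, so that $a\ge c(\log L)^2$. For $q\in(a\Z^2)^\Lambda$ define
\[
\Psi(q):=\langle K^*q,S-\bar S\rangle-\tfrac12\langle K^*q,GK^*q\rangle ,
\]
and let $\|q\|_1$ be the sum of the absolute values of the $2L^d$ coordinates of $q$. Taking $h=\nabla GK^*q$ in \eqref{eq:GD} gives
\begin{equation}\label{eq:Psi}
\E_\mu\,e^{\beta\Psi(q)}\le1\qquad\text{for every fixed }q.
\end{equation}
With the same $h$ we have $\Psi(q)=\langle h,\nabla S\rangle-\frac12\|h\|_2^2\le D(S)$. Hence $\Psi(q)-\frac\delta4\|q\|_1$ attains its maximum. Let $\hat q$ be the first maximizer in some fixed enumeration, and set
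\[
v:=\bar S+GK^*\hat q,\qquad V:=Kv,\qquad \sigma:=u-V .
\]
Adding $s$ to the coordinate $j$ of $\hat q$ changes $\Psi$ by $s\sigma_j-s^2\gamma/2$, and $a\gamma/2=\delta/8$. Comparing $\hat q$ with the competitors $s=\pm a$ yields
\[
|\sigma_j|\le\tfrac\delta4+\tfrac\delta8\quad\text{for all }j,
\qquad
\operatorname{sign}(\hat q_j)\,\sigma_j\ge\tfrac\delta4-\tfrac\delta8\quad\text{if }\hat q_j\ne0 .
\]
The first inequality gives $|V-u|\le\delta$. The second gives
\[
\Psi(\hat q)=\langle\hat q,\sigma\rangle+D(v)\ge\tfrac\delta8\|\hat q\|_1+D(V),
\]
where we also used that averaging does not increase $D$. Therefore, by \eqref{eq:Psi},
\[
\E_\mu\,e^{\beta D(V)}\le\sum_qe^{-\beta\delta\|q\|_1/8}\,\E_\mu\,e^{\beta\Psi(q)}\le\Big(\sum_{n\in\Z}e^{-\beta\delta a|n|/8}\Big)^{2L^d}.
\]
The right-hand side tends to $1$, because $a\ge c(\log L)^2$.
\end{proof}

\subsection{Reference path between winding sectors}\label{s24}
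We now lift the reference path of \cite{NZ} from Potts configurations to XY configurations.

\begin{prop}[Reference path]\label{prop:path}
For every fixed $z\in\Z^d$ there is a path $0=\phi_0,\dots,\phi_M$ with $M\le L^{O(1)}$, such that $\phi_M-t_z$ is constant and
\[
\max_jH(\phi_j)\le(1+o(1))\Gamma_L .
\]
\end{prop}

\begin{proof}
The function $\sqrt H$ is subadditive, because $\sqrt{2H(\phi)}$ is the $\ell^2$ norm of $e^{i\nabla\phi}-1$. Also $H(t_z)=O(L^{d-2})=o(\Gamma_L)$ for fixed $z$. By concatenation and symmetry it is thus enough to treat $z=e_1$. We index the rows in direction $1$ by $\Lambda'=(\Z/L\Z)^{d-1}$.

\smallskip
\emph{Lifting a set of rows.} For $A\subset\Lambda'$, let $n_A$ be the indicator of the edges from $(0,y)$ to $(1,y)$ with $y\in A$. Define the real functions
\[
\phi_A:=-2\pi G\nabla^*n_A,\qquad\eta_A:=2\pi n_A+\nabla\phi_A .
\]
Thus $\eta_A$ is the component of $2\pi n_A$ orthogonal to the gradients. Since $\nabla\phi_A\equiv\eta_A$ modulo $2\pi$, we have $H(\phi_A)\le\frac12\|\eta_A\|_2^2$. Clearly $\phi_\emptyset=0$. The function $\eta_{\Lambda'}$ equals $2\pi/L$ in direction $1$ and vanishes in the other directions, so $\phi_{\Lambda'}-t_{e_1}$ is constant modulo $2\pi$.

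Let $\partial A$ be the set of edges of $\Lambda'$ with exactly one endpoint in $A$. We claim that, uniformly in $A$,
\begin{equation}\label{eq:lift}
\tfrac12\|\eta_A\|_2^2\le(\pi+o(1))\,|\partial A|\log L+CL^{d-2}.
\end{equation}
Write the Fourier variable as $(k_1,k')$. Put $\lambda_1=2-2\cos k_1$, and let $\lambda'$ be the eigenvalue at $k'$ of the Laplacian $\Delta'\ge0$ of $\Lambda'$. Then
\[
\tfrac12\|\eta_A\|_2^2=\frac{2\pi^2}{L^d}\sum_{k_1,k'}|\widehat{\one_A}(k')|^2\frac{\lambda'}{\lambda_1+\lambda'},
\]
where the fraction is read as $1$ at the origin. The fraction decreases in $|k_1|\le\pi$, so comparison with an integral gives
\[
\frac1L\sum_{k_1}\frac{\lambda'}{\lambda_1+\lambda'}\le\frac1L+\sqrt{\frac{\lambda'}{\lambda'+4}}\le\frac1L+\frac{\sqrt{\lambda'}}2 .
\]
It follows that $\frac12\|\eta_A\|_2^2\le2\pi^2L^{d-2}+\pi^2\langle\one_A,\sqrt{\Delta'}\,\one_A\rangle$. Next,
\[
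\langle\one_A,\sqrt{\Delta'}\,\one_A\rangle=\frac1{2\sqrt\pi}\int_0^\infty\langle\one_A,(1-e^{-t\Delta'})\one_A\rangle\,\frac{dt}{t^{3/2}} .
\]
Let $Z_t$ be the continuous-time simple random walk on $\Z^{d-1}$ whose coordinates have variance $2t$. Splitting a translation into unit steps shows that
\[
\langle\one_A,(1-e^{-t\Delta'})\one_A\rangle=\tfrac12\E|A\triangle(A+Z_t)|\le\tfrac12|\partial A|\,\E|Z^1_t| .
\]
We have $\E|Z_t^1|\le2t$ for all $t$, and $\E|Z_t^1|\sim2\sqrt{t/\pi}$ as $t\to\infty$. So the range $t\le L^2$ contributes at most $(1/\pi+o(1))|\partial A|\log L$. The range $t>L^2$ contributes at most $|A|/L\le L^{d-2}$. This proves \eqref{eq:lift}.

\smallskip
\emph{Expanding a bridge.} Let $A$ run through the initial segments of the lexicographic order on $\Lambda'=\{0,\dots,L-1\}^{d-1}$. For $d=3$ this is the path of \cite{NZ}, which completes one bridge and then adds the adjacent lines one at a time. Every coordinate line of $\Lambda'$ meets $A$ in an interval. It therefore contains no edge of $\partial A$ if it is monochromatic, and two otherwise. A line in direction $j$ can be non-monochromatic only if its first $j-1$ coordinates agree with those of the last element of $A$. Hence
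\[
|\partial A|\le2(L^{d-2}+L^{d-3}+\dots+1),
\]
and \eqref{eq:lift} gives $\frac12\|\eta_A\|_2^2\le(1+o(1))\Gamma_L$.

\smallskip
\emph{Single-spin updates.} Between consecutive sets $A$ and $A\cup\{y\}$, interpolate $n_A$, $\phi_A$ and $\eta_A$ linearly. The congruence $\nabla\phi\equiv\eta$ persists on all edges but one, and $\|\eta\|_2^2$ is convex. So $H\le(1+o(1))\Gamma_L+2$ along the interpolation. Moreover $\|\phi_{A\cup\{y\}}-\phi_A\|_\infty\le2\pi\|G\|^{1/2}\le CL$. Divide each interpolation into $L^{d+1}$ equal steps, and carry out each step one vertex at a time. Every configuration so obtained is within $CL^{-d}$ of the interpolation in sup-norm, which changes $H$ by $O(1)$.
\end{proof}

Adding a configuration $\phi$ to a typical configuration costs at most about $\kappa H(\phi)$.

\begin{lem}[Cost of a shift]\label{lem:shift}
For all $b,\eps>0$ there is $c>0$ such that, for large $L$ and every $\phi\in\cX$ with $H(\phi)\le b\,\Gamma_L$,
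\[
\mu\big(H(\theta+\phi)-H(\theta)>(\kappa b+\eps)\Gamma_L\big)\le2e^{-c\Gamma_L}.
\]
\end{lem}

\begin{proof}
Put $a_e=1-\cos\nabla_e\phi\in[0,2]$ and $h_e=\sin\nabla_e\phi$. Then $\sum_ea_e\le b\Gamma_L$, $\sum_eh_e^2\le2b\Gamma_L$, and
\[
H(\theta+\phi)-H(\theta)=\sum_ea_e\cos\nabla_e\theta+\sum_eh_e\sin\nabla_e\theta=:Y_1+Y_2 .
\]
Let $\kappa_L(\beta')$ be the mean of $\cos\nabla_e\theta$ on $\Lambda$ at inverse temperature $\beta'$. By convexity of the pressure, $\limsup_L\kappa_L(\beta')\le\kappa(\beta')$ and $\kappa(\cdot)$ is right-continuous. So there is $t>0$ with $\kappa_L(\beta+2t)\le\kappa+\eps/(4b)$ for large $L$. Ginibre's inequality \cite{Gi} states that, for non-negative couplings, the mean of $\cos\nabla_e\theta$ is non-decreasing in each coupling. Applied to the couplings $\beta+sa_e$ with $0\le s\le t$, it gives
\[
\frac{d}{ds}\log\E_\mu e^{sY_1}\le\kappa_L(\beta+2t)\sum_ea_e\le(\kappa b+\eps/4)\Gamma_L .
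\]
Hence $\mu(Y_1>(\kappa b+\eps/2)\Gamma_L)\le e^{-t\eps\Gamma_L/4}$.

For $Y_2$, write $\beta\cos x+sh_e\sin x=J_e\cos(x-\alpha_e)$, where $J_e=(\beta^2+s^2h_e^2)^{1/2}\le\beta+s^2h_e^2/(2\beta)$. The Fourier coefficients of $e^{J_e\cos x}$ are positive. Expanding in Fourier series thus shows that the partition function with couplings $J_e$ and phases $\alpha_e$ is at most the one with all phases zero. Therefore
\[
\E_\mu e^{sY_2}\le e^{\sum_e(J_e-\beta)}\le e^{s^2b\Gamma_L/\beta}.
\]
Taking $s=\beta\eps/(4b)$ gives $\mu(Y_2>\eps\Gamma_L/2)\le e^{-\beta\eps^2\Gamma_L/(16b)}$.
\end{proof}

\subsection{Communication energy between winding sectors}\label{s25}
We turn to the deterministic lower bound. For a map $U=(U^1,U^2)$, write $U\times U'=U^1U'^2-U^2U'^1$. The \emph{Jacobian} $JU$ is the two-form with components $J_{ij}U=\partial_iU\times\partial_jU$, $i<j$. Two-forms are measured in the Euclidean norm. The Ginzburg--Landau energy on a domain $O$ is
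\[
E_\xi(U;O):=\int_O\frac12|\nabla U|^2+\frac{(1-|U|^2)^2}{4\xi^2}.
\]

\begin{thm}[Jerrard and Soner \cite{JS}; see also \cite{ABO}]\label{thm:JS}
Let $O\subset\R^d$ be an open cube, let $\xi_n\to0$, and let $U_n\in H^1(O;\R^2)$ satisfy $E_{\xi_n}(U_n;O)\le C|\log\xi_n|$. Then a subsequence of $JU_n$ converges, in the dual norm of $C_c^{0,\alpha}(O)$ for every $\alpha\in(0,1]$, to a measure $J$ with values in two-forms. Along this subsequence,
\[
|J|(O)\le\liminf_n\frac{E_{\xi_n}(U_n;O)}{|\log\xi_n|}.
\]
\end{thm}

The theorem holds on $\T^d$ as well. Compactness follows by applying it to the periodic extension and using a partition of unity. Taking $O=(0,n)^d$ gives the inequality on $\T^d$ up to a factor $(n/(n-1))^d$, and $n$ is arbitrary.

\begin{prop}[Energy of critical configurations]\label{prop:lower}
For large $L$, every $\theta\in\cC\setminus\cD$ and every $V:\Lambda\to\CC$ with $\max_x|V(x)-u(x)|\le\delta$ satisfy
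\[
D(V)\ge(1-\delta)(m-3\delta)^2\,\Gamma_L .
\]
\end{prop}

\begin{proof}
Suppose that the inequality fails for some $\theta$ and $V$ along a sequence $L\to\infty$. By symmetry we may assume that $F_{1,a_L}(\theta)\to1/2$ for some integers $a_L$.

\smallskip
\emph{Passage to the continuum.} Let $\widetilde V$ be the multilinear interpolation of $V$. By Jensen's inequality, $\frac12\int|\nabla\widetilde V|^2\le D(V)$. Let $\Pi$ be the nearest-point projection onto the closed unit disc, which is $1$-Lipschitz, and define
\[
U_L(x):=\Pi\Big(\frac{\widetilde V(Lx)}{m-3\delta}\Big),\qquad x\in\T^d .
\]
Then $\frac12\int|\nabla U_L|^2\le2\pi(1-\delta)\log L$. For every vertex $x$ we have
\begin{equation}\label{eq:cell}
|\widetilde V-u(x)|\le\delta+2d/R\le2\delta\qquad\text{on the cell }x+[0,1]^d .
\end{equation}
If $x$ is not a defect, it follows that $|\widetilde V|\ge m-3\delta$ on that cell. Since $\theta\notin\cD$, the set $\{|U_L|\ne1\}$ has measure at most $\xi_L^2:=2(2R+1)^d/L^2$. So the potential term in $E_{\xi_L}(U_L;\T^d)$ is at most $1/4$, and $|\log\xi_L|\sim\log L$. By Theorem~\ref{thm:JS}, along a subsequence $JU_L\to J$ in the dual norm of $C^{0,1/2}(\T^d)$, and
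\begin{equation}\label{eq:mass}
|J|(\T^d)\le2\pi(1-\delta).
\end{equation}

\smallskip
\emph{The coloring of the rows.} For $y\in\T^{d-1}$ let
\[
\omega_L(y):=\frac1{2\pi}\int_0^1(U_L\times\partial_1U_L)(x_1,y)\,dx_1-a_L .
\]
Suppose that the row $r$ indexed by $\lfloor Ly\rfloor$ is regular. Then $U_L(\cdot,y)$ takes values in the unit circle, and $\omega_L(y)+a_L$ is its degree. The discs of radius $2\delta$ in \eqref{eq:cell} avoid the origin, so this degree equals $W(r)$. Consequently $\omega_L$ is integer-valued outside a set of measure $o(1)$, and it vanishes on a set of measure $1/2+o(1)$.

Integration by parts in $x_1$ gives $\partial_j\omega_L=-\frac1\pi\int_0^1J_{1j}U_L\,dx_1$ for $j\ge2$, in the sense of distributions. So for every Sobolev vector field $X=(X_2,\dots,X_d)$ on $\T^{d-1}$,
\begin{equation}\label{eq:div}
\int_{\T^{d-1}}\omega_L\dv X=\frac1\pi\int_{\T^d}\sum_{j\ge2}X_j(y)\,J_{1j}U_L .
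\end{equation}
Every bounded function $g$ on $\T^{d-1}$ with mean zero is the divergence of a field $X$ with $\|X\|_{C^{0,1/2}}\le C\|g\|_\infty$. Indeed, take the gradient of the solution of Poisson's equation, and use the Calder\'on--Zygmund and Morrey inequalities. By \eqref{eq:div} and duality, $\omega_L-\int\omega_L$ is therefore a Cauchy sequence in $L^1$. The means $\int\omega_L$ are bounded, because $\omega_L$ vanishes on a set of measure $1/2+o(1)$. Along a further subsequence, $\omega_L$ converges in $L^1$ to a function $\omega$. This function is integer-valued, and $A:=\{\omega=0\}$ has measure exactly $1/2$.

\smallskip
\emph{Conclusion.} Let $L\to\infty$ in \eqref{eq:div}, for smooth $X$ with $|X|\le1$. By \eqref{eq:mass}, the total variation of $\omega$ is at most $|J|(\T^d)/\pi\le2(1-\delta)$. Since $\one_A=(1-|\omega|)^+$ is a $1$-Lipschitz function of $\omega$, we get $\Per(A)\le2(1-\delta)$. This contradicts Lemma~\ref{lem:bridge}.
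\end{proof}

\subsection{Proof of Theorem~\ref{thm:struct}}\label{s26}
Let $V$ be the field of Proposition~\ref{prop:smooth}.

\smallskip
(i) Proposition~\ref{prop:lower} and Markov's inequality give
\[
\mu(\cC)\le\mu(\cD)+2\exp\big(-\beta(1-\delta)(m-3\delta)^2\Gamma_L\big).
\]
The first term is negligible by Lemma~\ref{lem:defects}, and $\delta$ can be taken arbitrarily small.

\smallskip
(ii) With probability tending to one, $\theta\notin\cD$ and $D(V)\le\sqrt L$. On a regular row with $W\ne0$, the closed polygon traced by $V$ winds around the disc of radius $m-3\delta$, by \eqref{eq:cell}. Its length is thus at least $2\pi(m-3\delta)$, and by the Cauchy--Schwarz inequality the row contributes at least $c/L$ to $D(V)$. So there are only $O(L^{3/2})=o(L^{d-1})$ such rows. Hence $\mu(\Omega_0)\to1$.

Now fix $\eps>0$, and note that $H(t_w)\le\eps\Gamma_L$ for large $L$. By (i) and Lemmas~\ref{lem:defects} and~\ref{lem:shift}, the set of $\theta\in\Omega_0\setminus(\cC\cup\cD)$ with $H(\theta+t_w)-H(\theta)\le2\eps\Gamma_L$ has measure at least $1/2$ for large $L$. By Lemma~\ref{lem:stable}(b), its translate by $t_w$ lies in $\Omega_w$. Translations preserve $d\theta$, so $\mu(\Omega_w)\ge\frac12e^{-2\beta\eps\Gamma_L}$.

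\smallskip
(iii) Take the path of Proposition~\ref{prop:path} for $z=w'-w$. By Lemma~\ref{lem:stable}(b), we have $\theta+\phi_M\in\Omega_{w'}$ for all $\theta\in\Omega_w\setminus(\cC\cup\cD)$. Apply Lemma~\ref{lem:shift} to each $\phi_j$, with $b=1+\eps/2$ and with $\eps/2$ in place of $\eps$. This gives
\[
\mu(\Omega_w\setminus\cG_\eps)\le\mu(\cC)+\mu(\cD)+2(M+1)e^{-c\Gamma_L}\le e^{-c'\Gamma_L}
\]
for some $c'>0$ and all large $L$. By (ii), the right-hand side is $o(\mu(\Omega_w))$. \qed

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}\label{sec3}
It remains to turn the equilibrium estimates of Theorem~\ref{thm:struct} into statements about the dynamics, and to determine when $m>0$.

\subsection{Bounds on the tunneling time (Proof of Theorem~\ref{thm:main}(i))}
If $X_0$ has law $\mu(\,\cdot\mid\Omega_w)$, then the law of every $X_t$ is at most $\mu/\mu(\Omega_w)$. By Lemma~\ref{lem:stable}(a), the chain is in $\cC$ just before it first leaves $\Omega_w$. Hence
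\[
\PP\big(\tau^w_{\cX\setminus\Omega_w}\le T\big)\le T\,\frac{\mu(\cC)}{\mu(\Omega_w)} .
\]
For $T=e^{(\beta m^2-\eps)\Gamma_L}$ this tends to zero, by Theorem~\ref{thm:struct}(i) and (ii). The middle inequality in the statement holds because the sectors are disjoint.

For the upper bound, let $\tau$ be the first time $t\ge0$ with $X_t\in\Omega_{w'}$. Put $T=e^{(\beta\kappa+\eps)\Gamma_L}$ and
\[
g(\theta):=1-\E_\theta\big[(1-1/T)^\tau\big]\in[0,1].
\]
Then $\PP_\theta(\tau\ge T)\le2g(\theta)$. We have $g=0$ on $\Omega_{w'}$, and $g-Pg=(1-Pg)/T$ elsewhere. It follows that $\cE(g)\le1/T$.

Let $q_x(\theta)$ be the mean of $(g(\theta^{x,\alpha})-g(\theta))^2$ over a uniform angle $\alpha$. Every proposal is accepted with probability at least $e^{-4d\beta}$, so
\[
\int q_x\,d\mu\le2L^de^{4d\beta}\cE(g)\le2L^de^{4d\beta}/T .
\]
If $\theta$ and $\theta'$ differ only at $x$, then $(g(\theta)-g(\theta'))^2\le2q_x(\theta)+2q_x(\theta')$. Take the path of Theorem~\ref{thm:struct}(iii), let $x_j$ be the vertex updated in step $j$, and put $\cG=\cG_{\eps/(2\beta)}$. For $\theta\in\cG$ we have $g(\theta+\phi_M)=0$, and therefore
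\[
g(\theta)^2\le2M\sum_{j=1}^M\big[q_{x_j}(\theta+\phi_{j-1})+q_{x_j}(\theta+\phi_j)\big].
\]
On $\cG$ we also have $e^{-\beta H(\theta)}\le e^{(\beta\kappa+\eps/2)\Gamma_L}e^{-\beta H(\theta+\phi_j)}$ for every $j$. Integrating and using the translation invariance of $d\theta$, we obtain
\[
\int_\cG g^2\,d\mu\le8M^2L^de^{4d\beta}e^{-\eps\Gamma_L/2}.
\]
This is $o(\mu(\Omega_w))$ by Theorem~\ref{thm:struct}(ii). Since $\mu(\cG\mid\Omega_w)\to1$, the mean of $g$ under $\mu(\,\cdot\mid\Omega_w)$ tends to zero. Hence so does $\PP(\tau^w_{\Omega_{w'}}\ge T)$. \qed

\subsection{Mixing time and spectral gap (Proof of Theorem~\ref{thm:main}(ii))}\label{s32}
Take $w=e_1$. By Theorem~\ref{thm:struct}(ii), $\mu(\Omega_w)\to0$. By part (i), for every $\eps'>0$ the chain started from $\mu(\,\cdot\mid\Omega_w)$ stays in $\Omega_w$ up to time $e^{(\beta m^2-\eps')\Gamma_L}$ with probability tending to one. Until then its distance from $\mu$ is $1-o(1)$, which gives the bound on the mixing time.

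Lemma~\ref{lem:stable}(a) gives $\cE(\one_{\Omega_w})\le\mu(\cC)$. So $\rho_L\le2\mu(\cC)/\mu(\Omega_w)$ for large $L$, and Theorem~\ref{thm:struct}(i) and (ii) give the bound on the gap. \qed

\subsection{Langevin dynamics (Proof of Theorem~\ref{thm:main}(iii))}
The Langevin dynamics preserves $\mu$ and has bounded drift. From any starting point, the probability that some angle moves by more than $m/4$ within a time $L^{-d}$ is at most $e^{-cL^d}$. Observe the process at the multiples of $L^{-d}$, and apply Lemma~\ref{lem:stable}(b) with $z=0$. This gives
\[
\PP\big(\tau^w_{\cX\setminus\Omega_w}\le T\big)\le(TL^d+1)\Big(\frac{\mu(\cC\cup\cD)}{\mu(\Omega_w)}+e^{-cL^d}\Big),
\]
which tends to zero for $T=e^{(\beta m^2-\eps)\Gamma_L}$. The bound on the mixing time follows as in Subsection~\ref{s32}. \qed

\subsection{Range of temperatures (Proof of Corollary~\ref{cor:main})}
Fr\"ohlich and Pfister \cite{FP} proved the following. If $p$ is differentiable at $\beta$, then the extremal translation-invariant Gibbs measures are the rotations of the one obtained from the boundary condition $\theta\equiv0$. So $m(\beta)=m^*(\beta)$ at these points. The function $m^*$ is non-decreasing by Ginibre's inequality, and the convex function $p$ is differentiable outside a countable set. This proves (i).

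For (ii) it suffices to show that $m(\beta)^2\ge1-C_d/\beta$ for every $\beta$, where $C_d:=4C_0$. Suppose that an ergodic Gibbs measure $\nu$ has $1-|\nu(S_0)|^2>C_d/\beta$. Note that $Q_1(B)=1-|u_B|^2$. By the ergodic theorem we can fix $r\ge8$ such that $\nu(Q_1(B)\ge C_d/\beta)\ge3/4$ for cubes $B$ of side $r$.

Place $n=\lfloor(L-2)/r\rfloor^d$ disjoint cubes of side $r$ in a box of side $L-2$. Let $A$ be the event that $Q_1\ge C_d/\beta$ for at least half of them, so that $\nu(A)\ge1/2$. The marginals of $\nu$ and $\mu$ on the box are both mixtures of Gibbs measures with boundary conditions, and hence $\mu(A)\ge e^{-CL^{d-1}}$. On the other hand, Lemma~\ref{lem:fluct} with $\ell=1$ gives $\mu(A)\le2^ne^{-nr^{d-2}/4}\le e^{-n}$. Since $n$ is of order $L^d$, this is a contradiction for large $L$. \qed

\end{document}
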